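\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{ex}{Example}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\OO}{{\mathbb O}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\Bc}{\overline{\mathbb B}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Hs}{{\mathcal H}}
\newcommand{\Co}{{\mathcal C}}
\newcommand{\Po}{{\mathcal P}}
\newcommand{\Nil}{{\mathcal N}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hyp}{{}_2F_1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\title[Constant $Q$-curvature in rank one]{Holographic classification of
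constant $Q$-curvature in rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the structures of constant $Q$-curvature, of every order in the
range of the complementary series, on the punctured boundary spheres of all
hyperbolic spaces. In particular, we find all positive entire solutions of the
corresponding Hardy--Littlewood--Sobolev equations on the Heisenberg groups and
on their quaternionic and octonionic analogues, with no condition at infinity.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and formulation of the main result}

Our point of departure is the holographic formulas of \cite{GJ} and \cite{J}.
They compute each of Branson's $Q$-curvatures \cite{Br} from the boundary
behaviour of eigenfunctions on an Einstein space of one more dimension. These
formulas are local. Here we use the interior space for a global problem, namely
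to find the structures whose $Q$-curvature is constant. We solve it on the
boundaries of the non-compact symmetric spaces of rank one.

Let $\F$ be one of $\R,\C,\HH,\OO$, and let $d=\dim_\R\F$. Let $m\ge2$, with
$m=2$ if $\F=\OO$. The unit ball $\BB\subset\F^m$ carries a hyperbolic metric,
for which the square of the hyperbolic cosine of the distance is
$\Phi(z,w)/(\rho(z)\rho(w))$. Here
$$
\rho(z)=1-|z|^2 \quad\mbox{and}\quad \Phi(z,w)=\Big|1-\sum\bar z_iw_i\Big|^2;
$$
for $\F=\OO$, see \eqref{Phi}. The sphere $\Sp=\partial\BB$ inherits a
conformal, CR, quaternionic contact or octonionic contact structure. Its
homogeneous dimension is $2h$, where $h=d(m+1)/2-1$. Throughout, we fix $\gamma$
with
\begin{equation}\label{range}
0<\gamma<h \quad (\F=\R,\C), \qquad 0<\gamma<h+2-d \quad (\F=\HH,\OO).
\end{equation}
This is the range of the spherical complementary series. We set
$$
a=\frac{h-\gamma}{2},\qquad b=\frac{h+\gamma}{2},\qquad p=\frac ba .
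$$
Let $\sigma$ be the uniform probability measure on $\Sp$, and let
\begin{equation}\label{G}
Gf(z)=\kappa\int_\Sp\Phi(z,\eta)^{-a}f(\eta)\,d\sigma(\eta),\quad z\in\Bc,
\end{equation}
where $\kappa$ is chosen so that $G1=1$ on $\Sp$. In the interior, $\rho^aGf$ is
an eigenfunction of the hyperbolic Laplacian. On $\Sp$, the operator $G$ inverts
a multiple $P_{2\gamma}$ of the scattering operator \cite{GZ}. For integer
$\gamma$ and $\F=\R,\C$, this is a multiple of the conformally invariant power
of the Laplacian \cite{GJMS}, or of the sub-Laplacian \cite{GG}, \cite{BFM}.

Multiplying the standard metric or contact form by $u^{1/a}$ gives a structure
whose $Q$-curvature of order $2\gamma$ is a multiple of $u^{-p}P_{2\gamma}u$.
For $\gamma=1$, it is a multiple of the scalar curvature. Thus, after scaling,
the equation of constant $Q$-curvature reads
\begin{equation}\label{eq}
u=G(u^p) \quad\mbox{on $\Sp$}.
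\end{equation}

The following theorem gives all its solutions, and allows a singular point.

\begin{thm}\label{main}
Assume \eqref{range}. Let $u\ge0$ be a measurable function on $\Sp$, not zero
almost everywhere, which satisfies \eqref{eq} almost everywhere. Suppose that
$u$ is locally bounded on $\Sp\setminus\{e\}$ for some $e\in\Sp$, or that
$u\in L^{p+1}(\Sp)$. Then, for some $v\in\BB$,
\begin{equation}\label{bubble}
u=\left(\frac{\rho(v)}{\Phi(\cdot,v)}\right)^a \quad\mbox{almost everywhere}.
\end{equation}
\end{thm}

The functions \eqref{bubble} describe the images of the standard structure under
the isometries of $\BB$. The Cayley transform identifies $\Sp\setminus\{e\}$
with the group $\Nil=\F^{m-1}\times\operatorname{Im}\F$. For $\F=\C$, this is
the Heisenberg group. Let $\|(x,t)\|=(|x|^4+|t|^2)^{1/4}$ be the gauge and
$\Delta_b$ the sub-Laplacian of $\Nil$.

\begin{corr}\label{group}
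Assume \eqref{range}. Let $w\ge0$ be a non-zero function on $\Nil$ which is
locally bounded or in $L^{p+1}(\Nil)$, and which solves
\begin{equation}\label{HLS}
w(\xi)=\int_\Nil\|\xi^{-1}\eta\|^{2\gamma-2h}\,w(\eta)^p\,d\eta .
\end{equation}
Then, up to a left translation, a dilation and a constant factor,
$$
w(x,t)=\big((1+|x|^2)^2+|t|^2\big)^{-a}.
$$
The same conclusion holds for every smooth positive solution on $\Nil$ of the
Yamabe equation $-\Delta_bw=w^{(h+1)/(h-1)}$, where $\gamma=1<h$. For $\F=\C$
and integers $1\le\gamma<m$, it holds for every smooth positive solution of
$P_{2\gamma}w=w^p$, where $P_{2\gamma}$ is the CR invariant power of
$-\Delta_b$.
\end{corr}

For $\F=\R$, these results are known. They are due to Obata \cite{Ob} and
Caffarelli, Gidas and Spruck \cite{CGS} for $\gamma=1$, to Lin \cite{Lin} and
Wei and Xu \cite{WX} for integer $\gamma$, and to Chen, Li and Ou \cite{CLO} and
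Li \cite{Li} in general. Except in \cite{Ob}, the proofs move planes or spheres.
Identities of Obata's type, which also apply on Einstein manifolds, were found
for $\gamma=2$ in \cite{Ve} and for $\gamma=3$ in \cite{LW}.

The other hyperbolic spaces have no reflections in hypersurfaces. For $\F=\C$
and $\gamma=1$, Jerison and Lee \cite{JL} classified the solutions of finite
energy. That hypothesis was removed for $m=2$ in \cite{CLMR}, and was replaced
by decay or integrability conditions for $m>2$ in \cite{FV}. Frank and Lieb
\cite{FL} found the optimizers of the Hardy--Littlewood--Sobolev inequality for
all $\gamma$. They use the second variation, so their proof does not apply to
other solutions of the Euler--Lagrange equation \eqref{HLS}. The classification
for $\F=\C$ is asserted by Prajapat and Varghese \cite{PV}, who use a variant of
moving planes. We have not verified their argument and make no use of it;
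Remark \ref{planes} describes the obstacle which such an argument has to
overcome.

For $\F=\HH,\OO$, the optimizers were found by Christ, Liu and Zhang
\cite{CLZ1}, \cite{CLZ2}. Garofalo and Vassilev \cite{GV} conjectured the
classification of the finite energy solutions of the Yamabe equation on groups
of Heisenberg type, and proved it on $\Nil$ under a symmetry assumption. For
$\F=\HH$, that assumption was removed in \cite{IMV}. Corollary \ref{group}
proves the conjecture on all the groups $\Nil$, without the condition on the
energy. We know of no earlier classification for $\F=\OO$, and of none for
$\F=\HH$ with $\gamma\ne1$ or with unrestricted behaviour at infinity.

The proof of Theorem \ref{main} takes place in the ball. It uses
\begin{itemize}
\item a nonlinear extension $U$ of $u$ to $\BB$, and
\item a Hessian of $U$, which takes values in a convex cone and satisfies an
integral equation with a positive symmetric kernel.
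\end{itemize}
The Lorentzian trace of this Hessian is a positive supersolution of a linear
equation, and its diagonal entries are subsolutions. Comparing the two forces
the Hessian to have rank one. The idea of playing a positive supersolution
against other derivatives of a solution comes from work on De Giorgi's
conjecture \cite{BCN}, \cite{AC}. The idea of commuting derivatives in an
ambient space comes from \cite{GJMS}.

Section \ref{intertwining} introduces the operators on the ball and proves the
relations between them. Section \ref{extension} constructs and estimates $U$.
Theorem \ref{main} is proved in Section \ref{classification}, and Corollary
\ref{group} in Section \ref{nilpotent}.

\section{Intertwining relations}\label{intertwining}

We first collect standard facts on the ball model (see \cite{Mo}, \S19, and
\cite{CDKR}). The space $\F^m$ is the union of its \emph{lines}. These are real
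subspaces of dimension $d$, any two of which meet only at $0$. Let $\pi_z$ be
the orthogonal projection onto the line through $z\ne0$. The function
$|z|^2|\pi_zw|^2$ is a polynomial which is symmetric in $z$ and $w$, and
\begin{equation}\label{Phi}
\Phi(z,w)=1-2z\cdot w+|z|^2|\pi_zw|^2 ,
\end{equation}
where the dot is the real scalar product. By the symmetry, the restriction of
$\pi_v$ to any line is a multiple of an isometry. We write
$\Phi_v=\Phi(\cdot,v)$. For $v\ne0$,
\begin{equation}\label{Phi-dist}
\Phi_v(y)=|v|^2\,\big|\pi_vy-v/|v|^2\big|^2 .
\end{equation}
Call a translate of the orthogonal complement of a line a \emph{hyperplane}.
Then $\Phi_v$ is a multiple of the squared Euclidean distance to a hyperplane.
For $z,w\in\Bc$ and $0\le r\le1$, we have
\begin{equation}\label{Phi-est}
\rho(z)\rho(w)+\tfrac14|z-w|^4\le\Phi(z,w)\le4,\qquad
\Phi(rz,w)\ge\tfrac14\Phi(z,w).
\end{equation}
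The first inequality follows from $\Phi(z,w)\ge(1-z\cdot w)^2$, and the others
follow from \eqref{Phi-dist}.

We identify quadratic forms with symmetric matrices. A form $A$ is called
\emph{Hermitian} if it is a multiple of $|\cdot|^2$ on each line. In that case
$d\cdot A(v)=|v|^2\tr(\pi_vA)$. For any symmetric matrix $T$, the form
$|v|^2\tr(\pi_vT)$ is Hermitian and has trace $d\tr T$, as one sees for $T$ of
rank one.

An isometry $\varphi$ of $\BB$ extends smoothly to $\Bc$. With
$v=\varphi^{-1}(0)$ and $j=\rho(v)/\Phi_v$, it satisfies
\begin{equation}\label{moebius}
\rho\circ\varphi=j\rho,\qquad
\Phi(\varphi z,\varphi w)=j(z)j(w)\Phi(z,w).
\end{equation}
Its Jacobian is $j^{h+1}$ on $\BB$ and $j^h$ on $\Sp$. We set
$\varphi_sU=j^s\,U\circ\varphi$.

Let
$$
\nu=dm/2 \quad\mbox{and}\quad s'=s+1-d/2 \quad\mbox{for $s\in\R$}.
$$
Condition \eqref{range} says that $\gamma$, $a$ and $a'$ are positive. Note that
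$\nu-a-a'=\gamma$. We normalize the Lebesgue measure $dw$ so that $\BB$ has
volume $1/\nu$, and we put $d\mu=\rho\,dw$. Unless stated otherwise, constants
$C$ depend only on $\F$, $m$ and $\gamma$.

\begin{lem}\label{integrals}
For $s,s'>0$, $z\in\Bc$ and integers $k\ge1$,
\begin{align}
\int_\Sp\Phi(z,\eta)^{-s}d\sigma(\eta)&=\hyp(s,s';\nu;|z|^2),\label{int-S}\\
\int_\BB\rho(w)^{k-1}\Phi(z,w)^{-s}dw
&=\frac{(k-1)!}{(\nu)_k}\,\hyp(s,s';\nu+k;|z|^2).\label{int-B}
\end{align}
\end{lem}

\begin{proof}
On $\R^d$ we have
\begin{equation}\label{lap}
\Delta|x|^{-2s}=4ss'|x|^{-2s-2}.
\end{equation}
By Pizzetti's formula, the mean of $|x|^{-2s}$ over a sphere of radius $r<1$
about a unit vector is therefore $\hyp(s,s';d/2;r^2)$. Now \eqref{int-S} follows
from \eqref{Phi-dist} and $\int|\pi_z\eta|^{2i}d\sigma=(d/2)_i/(\nu)_i$. Polar
coordinates give \eqref{int-B}.
\end{proof}

In particular, $1/\kappa=\hyp(a,a';\nu;1)$. We introduce the symmetric kernel
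$$
\mathsf k(z,w)=\Phi(z,w)^{-a-1}\,
\hyp\left(a+1,a'+1;2;\frac{\rho(z)\rho(w)}{\Phi(z,w)}\right)
$$
on $\BB\times\BB$. For functions $\psi,F$ on $\BB$ and $f$ on $\Sp$, let
\begin{align*}
K\psi(z)&=\kappa_1\int_\BB\mathsf k(z,w)\psi(w)\,d\mu(w),\\
\G(f,F)(z)&=Gf(z)+\kappa aa'\rho(z)\int_\BB\mathsf k(z,w)F(w)\,dw,
\end{align*}
where $\kappa_1=\nu(\nu+1)/\hyp(a+1,a'+1;\nu+2;1)$. Both operators preserve
positivity. For $F\in C(\Bc)$ we abbreviate $\G F=\G(F|_\Sp,F)$.

\begin{prop}\label{kernels}
\textup{(i)} We have $\G1=1$ and $K1=1$. For every isometry $\varphi$,
$$
\varphi_aG=G\varphi_b,\qquad \varphi_a\G(f,F)=\G(\varphi_bf,\varphi_bF),\qquad
\varphi_{a+1}K=K\varphi_{b+1}.
$$
Consequently, for $v\in\BB$,
\begin{equation}\label{on-bubbles}
\G\Phi_v^{-b}=\rho(v)^{-\gamma}\Phi_v^{-a},\qquad
K\Phi_v^{-b-1}=\rho(v)^{-\gamma}\Phi_v^{-a-1}.
\end{equation}

\textup{(ii)} We have $\mathsf k\ge\Phi^{-a-1}$, and $\mathsf k$ is bounded on
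each set $|z-w|\ge\varepsilon>0$. There is $q>1$ such that
$\sup_z\int\mathsf k(z,w)^qd\mu(w)<\infty$.

\textup{(iii)} $\G$ is bounded from $L^1(\Sp)\oplus L^1(\BB)$ to $L^1(\BB)$. If
$\psi\in L^1(\mu)$ and $F\in L^1(\BB)$ are locally bounded in $\BB$, and
$f\in L^1(\Sp)$, then $K\psi$ and $\G(f,F)$ are continuous in $\BB$.
\end{prop}

\begin{proof}
(i) Expanding $\mathsf k$ and using Lemma \ref{integrals}, we find
$$
\G1(z)=\kappa\sum_{k\ge0}\frac{(a)_k(a')_k}{k!\,(\nu)_k}\,\rho(z)^k\,
\hyp(a+k,a'+k;\nu+k;|z|^2).
$$
The sum is the Taylor series of $\hyp(a,a';\nu;\cdot)$ about $|z|^2$, evaluated
at $|z|^2+\rho(z)=1$. All terms are positive, so it may be rearranged, and it
equals $1/\kappa$. The same calculation with $(a+1,a'+1,\nu+2)$ in place of
$(a,a',\nu)$ gives $K1=1$. The covariance follows from \eqref{moebius} and
$a+b=h$ by counting powers of $j$. Applied to constants, it gives
\eqref{on-bubbles}.

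(ii) The first two claims follow from the series and from \eqref{Phi-est}. Since
$a+a'>0$, the function $\hyp(a+1,a'+1;2;x)$ is comparable to $(1-x)^{-a-a'}$ on
$[0,1)$. Let $\tilde{\mathsf k}$ be the kernel which belongs to a parameter
$\tilde a\in(a,h/2)$. Then $\mathsf k^q\le C\tilde{\mathsf k}$ for $q$ close to
$1$, and $\int\tilde{\mathsf k}\,d\mu$ is constant by (i).

(iii) The boundedness follows from \eqref{int-B}, the symmetry of $\mathsf k$
and $K1=1$. The continuity follows from (ii) by uniform integrability.
\end{proof}

\begin{lem}\label{bootstrap}
Let $V,T\ge0$ on $\BB$, with $VT\in L^1(\mu)$ and $T\le K(VT)$. Let
$z_0\in\Bc$, and suppose that $V\le M$ where $|z-z_0|<2\varepsilon$. Then
$$
T\le C(M,\varepsilon)\,\|VT\|_{L^1(\mu)} \quad
\mbox{where $|z-z_0|<\varepsilon$}.
$$
\end{lem}

\begin{proof}
By Proposition \ref{kernels}(ii) and Young's inequality, $K$ maps $L^r(\mu)$ to
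$L^t(\mu)$, where $1/t=\max(1/r-1+1/q,0)$. Take two balls about $z_0$. On the
smaller one, the part of $VT$ outside the larger one contributes at most a
multiple of $\|VT\|_{L^1(\mu)}$ to $K(VT)$. Hence an $L^r$ bound for $VT$ on the
larger ball gives an $L^t$ bound for $T$, and so for $VT$, on the smaller ball.
Starting from $r=1$, we reach $t=\infty$ in finitely many steps.
\end{proof}

We now define the Hessian. Let $s,s'>0$. To a function $U$ and a point $z$ we
attach the quadratic polynomial $\Hs_sU(z)$ on $\F^m$ given by
\begin{equation}\label{hess}
\Hs_sU(z)(z+v)=U(z)-\frac1s\nabla U(z)\cdot v
+\frac{|v|^2}{4ss'}\tr\big(\pi_v\nabla^2U(z)\big).
\end{equation}
Its quadratic part is Hermitian and has trace $d\,\Delta U(z)/(4ss')$. The
coefficients of the polynomial \eqref{hess} are given by differential operators
with polynomial coefficients, so $\Hs_s$ acts on distributions. We let $K$ act
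on polynomial-valued functions coefficientwise. For a quadratic polynomial $H$
with quadratic part $A$, we set
$$
\tau(H)=H(0)-\frac1d\tr A .
$$
Note that $\tau(\Phi_v)=\rho(v)$.

\begin{lem}\label{dense}
Let $s,s'>0$. Wherever $\Phi_v(z)>0$,
\begin{equation}\label{hess-bubble}
\Hs_s(\Phi_v^{-s})(z)=\Phi_v(z)^{-s-1}\,\Phi_v .
\end{equation}
The functions $\Phi_v^{-s}$ with $v\in\BB$ span a dense subspace of $C^2(\Bc)$.
\end{lem}

\begin{proof}
Let $L$ be a line. By \eqref{Phi-dist}, the function $t\mapsto\Phi_v(z+t)$ on
$L$ is constant or a multiple of $|t-t_0|^2$ with $t_0\in L$. So
\eqref{hess-bubble} holds on $z+L$ by \eqref{lap}, and these sets cover $\F^m$.

Let $\mathcal M_s$ be the closed span. Apply $\Hs_s$ to $\Phi(z,v)^{-s}$ in the
variable $v$. By \eqref{hess-bubble}, we get $\Phi_y\Phi_v^{-s-1}\in\mathcal
M_s$ for all $y\in\F^m$. Hence $\Phi_y\mathcal M_{s+1}\subset\mathcal M_s$. The
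span of the $\Phi_y$ contains all affine functions, and $1\in\mathcal M_{s+k}$
for all $k\ge0$. Thus $\mathcal M_s$ contains all polynomials.
\end{proof}

The lemma has two immediate consequences. First, $G$ and $\G$ are contractions
for the supremum norm. So $\G F$ is continuous on $\Bc$, with boundary values
$G(F|_\Sp)$, for every $F\in C(\Bc)$, because this is true for $F=\Phi_v^{-b}$.
Secondly, for $y\in\Bc$,
\begin{equation}\label{hess-cov}
\begin{split}
\Hs_s(\varphi_sU)(z)(y)&=j(z)^{s+1}j(y)^{-1}\,\Hs_sU(\varphi z)(\varphi y),\\
\tau\big(\Hs_s(\varphi_sU)(z)\big)&=j(z)^{s+1}\,\tau\big(\Hs_sU(\varphi z)\big).
\end{split}
\end{equation}
Indeed, these identities of differential operators hold for $U=\Phi_v^{-s}$ by
\eqref{moebius} and \eqref{hess-bubble}.

For a function $F$ on $\BB$ and $r<1$, we write $F_r(z)=F(rz)$.

\begin{thm}\label{commute}
Let $F$ be continuous in $\BB$. Assume that $F_r|_\Sp\to f$ in $L^1(\Sp)$ as
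$r\to1$, and that $\Hs_bF\in L^1(\mu)$. Then
\begin{equation}\label{master}
\Hs_a\,\G(f,F)=K\,\Hs_bF
\end{equation}
as distributions on $\BB$.
\end{thm}

\begin{proof}
For $F=\Phi_v^{-b}$, this follows from \eqref{on-bubbles} and
\eqref{hess-bubble}. By Lemma \ref{dense}, it follows for all $F\in C^2(\Bc)$.

In general, \eqref{hess} shows that $\nabla F$ and the functions
$\tr(\pi_v\nabla^2F)$ are locally integrable. So mollifications of $F_r$
converge to $F_r$ uniformly on $\Bc$, and their images under $\Hs_b$ converge in
$L^1$. Hence \eqref{master} holds for $F_r$. Now
\begin{equation}\label{dilate}
\Hs_bF_r(z)(y)=\Hs_bF(rz)(ry).
\end{equation}
Since $\rho(z)\le\rho(rz)$, dilations are uniformly bounded on $L^1(\mu)$ for
$r$ near $1$. So $\Hs_bF_r\to\Hs_bF$ in $L^1(\mu)$. Likewise, $F\in L^1(\BB)$
and $F_r\to F$ in $L^1(\BB)$. We let $r\to1$ and use Proposition \ref{kernels}.
\end{proof}

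Two special cases explain these operators.

\begin{ex}
Let $\F=\C$. Then $s^2\Hs_sU(z)(y)$ is the complex Hessian of the homogeneous
function $|\zeta_0|^{-2s}U(\zeta/\zeta_0)$ on $\C\times\C^m$, taken at the point
$(1,z)$ in the direction $(1,y)$. The functional $\tau$ is the trace with
respect to the ambient metric of signature $(1,m)$. For $\F=\HH,\OO$, the
quadratic part of \eqref{hess} is a multiple of the Hessian used by Alesker
\cite{Al1}, \cite{Al2}.
\end{ex}

\begin{ex}
Let $\gamma=1$. Then \eqref{on-bubbles} and Lemma \ref{dense} give
$\tau(\Hs_a\G F)=F$. So $\G$ solves the Dirichlet problem for the operator
$\tau\circ\Hs_a$. Up to powers of $\rho$, this operator is the hyperbolic
Laplacian shifted by a constant.
\end{ex}

\section{Holographic extension of solutions}\label{extension}

Let $\Co$ be the closed convex cone of polynomials $H$ of degree at most two on
$\F^m$, with Hermitian quadratic part, such that
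$$
H\ge0\ \mbox{ on $\F^m$}\quad\mbox{and}\quad\tau(H)\ge0.
$$
Let $H\in\Co$ and $z\in\BB$, with $U=H(z)>0$. We write
$$
H(z+v)=U+\xi\cdot v+A(v)
$$
and define
\begin{equation}\label{split}
R(z+v)=U\,\Phi\Big(v,-\frac{\xi}{2U}\Big),\qquad E=H-R,\qquad D=-\tau(E).
\end{equation}
We call $R$ the part of rank one of $H$ at $z$. It is either a positive
constant, or a positive multiple of the squared distance to a hyperplane.
Finally, let
$$
\hH=H-cE,\qquad c=\gamma/b'=1-a'/b'\in(0,1).
$$

\begin{lem}\label{algebra}
\textup{(i)} We have
\begin{equation}\label{seminorm}
\big|\sqrt{H(z+v)}-\sqrt{A(v)}\big|\le\sqrt U .
\end{equation}
Moreover, $H\le4H(0)$ on $\Bc$, $H(0)\le2U+\frac2d\tr A$ and
$|\xi|^2\le4UH(0)$.

\textup{(ii)} $E(z+v)$ is a non-negative Hermitian form in $v$. We have $D\ge0$,
with equality only if $E=0$.

\textup{(iii)} $\hH\in\Co$, $(1-c)H\le\hH\le H$ and $\tau(\hH)=\tau(H)+cD$.
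\end{lem}

\begin{proof}
The homogenization of $H$ is a non-negative quadratic form, so its square root
is a seminorm. This gives \eqref{seminorm}, at every point $z$, and also
$(\xi\cdot v)^2\le4UA(v)$. The other claims in (i) follow from
$A(v)\le|v|^2\frac1d\tr A\le|v|^2H(0)$.

On the line through $v$ we have $A=\alpha|\cdot|^2$ for some $\alpha$, and the
last inequality for $\xi$ gives $|\pi_v\xi|^2\le4U\alpha$. This says that the
Hermitian form
$$
A_E(v)=E(z+v)=A(v)-|v|^2|\pi_v\xi|^2/(4U)
$$
is non-negative. Moreover,
\begin{equation}\label{D}
d\cdot D=\tr A_E-d\cdot A_E(z)=\tr\big(A_E(I-|z|^2\pi_z)\big)\ge\rho(z)\tr A_E .
\end{equation}
This proves (ii). Part (iii) follows because $0\le E\le H$.
\end{proof}

When $H=\Hs_aU(z)$ for a positive function $U$, we always take the decomposition
\eqref{split} at the same point $z$. Then $H(z)=U(z)$ and $\xi=-\nabla U(z)/a$.

\begin{lem}\label{chain}
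Let $U$ be positive and continuous in $\BB$. Assume that $H=\Hs_aU$ is locally
integrable with values in $\Co$. Then
$$
\Hs_b(U^p)=U^{p-1}\hH .
$$
\end{lem}

\begin{proof}
By Lemma \ref{algebra}(i), $\nabla U$ is locally square integrable. So the chain
rule below is justified by mollification. The constant and linear terms agree,
since $p/b=1/a$. Put $X=|v|^2\tr(\pi_v\nabla^2U)$ and
$Y=|v|^2|\pi_v\nabla U|^2/U$. After division by $U^{p-1}$, the quadratic terms
on the two sides are
$$
\frac{p}{4bb'}\big(X+(p-1)Y\big)\quad\mbox{and}\quad
(1-c)\frac{X}{4aa'}+c\,\frac{Y}{4a^2}.
$$
They agree because $p-1=\gamma/a$.
\end{proof}

From now on, a \emph{solution with exceptional point $e$} is a positive
continuous function $u$ on $\Sp\setminus\{e\}$, with $f=u^p\in L^1(\Sp)$, such
that $u=Gf$ on $\Sp\setminus\{e\}$. If $\varphi$ is an isometry, then
$\varphi_au$ is a solution with exceptional point $\varphi^{-1}(e)$. By
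\eqref{Phi-est}, $u\ge\kappa4^{-a}\|f\|_{L^1}$. Raising this to the power $p$
and integrating, we obtain the universal bound
\begin{equation}\label{mass}
\|u\|_{L^1}=\|f\|_{L^1}\le C .
\end{equation}
Formula \eqref{int-S}, with $s$ slightly larger than $a$, shows that the kernel
of $G$ is uniformly integrable. So $Gf$ is continuous on $\Bc\setminus\{e\}$.
The same is true of the harmonic extension $\Po u$ of $u$, given by the
classical Poisson integral.

\begin{prop}\label{existence}
Let $u$ be a solution with exceptional point $e$. The functions
$$
U_0=Gf,\qquad U_{i+1}=\G(f,U_i^p)
$$
increase to a continuous function $U$ on $\BB$ with $Gf\le U\le\Po u$. The
Hessian $H=\Hs_aU$ is integrable and takes values in $\Co$. With $V=U^{p-1}$, it
satisfies
\begin{equation}\label{hess-eq}
H=K(V\hH),\qquad \int_\BB V\hH(0)\,d\mu\le C .
\end{equation}
The function which belongs to $\varphi_au$ is $\varphi_aU$.
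\end{prop}

\begin{proof}
Call a continuous function $W$ on $\BB$ admissible if $Gf\le W\le\Po u$ and
$\Hs_aW$ is locally integrable with values in $\Co$.

The function $Gf$ is admissible. Indeed, by \eqref{hess-bubble}, $\Hs_aGf(z)$ is
a positive superposition of the polynomials $\Phi_\eta\in\Co$, $\eta\in\Sp$. For
$r<1$, the function $\Phi_{r\eta}^{-a}$ is subharmonic, and so is bounded by its
Poisson integral. By \eqref{Phi-est} and dominated convergence, the same holds
for $r=1$. Integration against $f\,d\sigma$ gives $Gf\le\Po u$.

Now let $W$ be admissible and $F=W^p$. By Jensen's inequality,
$(Gf)^p\le F\le\Po f$. Hence $F_r\to f$ pointwise on $\Sp\setminus\{e\}$. Since
$(\Po f)_r\to f$ in $L^1(\Sp)$, also $F_r\to f$ in $L^1(\Sp)$. By Lemmas
\ref{algebra} and \ref{chain}, $\Hs_bF$ takes values in $\Co$. In particular,
$F$ is subharmonic, and Green's formula gives
$$
\int(r^2-|z|^2)_+\,\Delta F\,dz\le C\int_\Sp F_r\,d\sigma\le C\|f\|_{L^1}.
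$$
Lemma \ref{algebra}(i) shows that $\Hs_bF(z)(0)\le2F(z)+C\Delta F(z)$. So
\eqref{mass} yields
\begin{equation}\label{L1}
\int_\BB\Hs_bF(z)(0)\,d\mu(z)\le C .
\end{equation}
On $\Co$, the value at $0$ controls all coefficients. Hence Theorem
\ref{commute} applies to $W_*=\G(f,F)$, and
\begin{equation}\label{step}
\Hs_aW_*=K\Hs_bF
\end{equation}
takes values in $\Co$. In the same way, using \eqref{dilate}, we see that
$\G F_r$ is subharmonic. It is continuous on $\Bc$, so it is bounded by the
Poisson integral of its boundary values $G(F_r|_\Sp)$. These tend to $u$ in
$L^1(\Sp)$, and $\G F_r\to W_*$ in $L^1(\BB)$. Therefore $W_*\le\Po u$. Clearly
$W_*\ge Gf$, and $W_*$ is continuous. So $W_*$ is admissible.

Thus all $U_i$ are admissible. They increase because $\G$ preserves order. The
limit satisfies $U=\G(f,U^p)$, and is continuous by Proposition
\ref{kernels}(iii). By \eqref{L1} and \eqref{step}, the functions
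$\Hs_aU_{i+1}$ are bounded in $L^q(\mu)$. So $\Hs_aU$ lies in $L^q(\mu)$ and
takes values in $\Co$, and $U$ is admissible. For $W=U$, the relations
\eqref{step} and \eqref{L1} become \eqref{hess-eq}. The last claim follows from
Proposition \ref{kernels}(i).
\end{proof}

We write $H_z$ for the value of $H$ at $z$, and similarly for $\hH$, $R$ and
$E$.

\begin{prop}\label{estimates}
We have $U\in C^1(\BB)$. The function $H$ is continuous in $\BB$, and it is
bounded outside every neighbourhood of $e$. For all $z\in\BB$ and
$0<\delta\le1$,
\begin{equation}\label{interpol}
U(z)\le C\big(\delta^{-a}+\delta^2H_z(0)\big).
\end{equation}
\end{prop}

The constant in \eqref{interpol} does not depend on the solution.

\begin{proof}
For fixed $y$, the function $T(z)=H_z(y)$ satisfies $T\le K(VT)$ and
$VT\le(1-c)^{-1}V\hH(y)\in L^1(\mu)$. Since $U\le\Po u$, the function $V$ is
bounded outside every neighbourhood of $e$. By Lemma \ref{bootstrap}, so is $H$.
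Then $H$ is continuous by Proposition \ref{kernels}(iii). As $\Delta U$ is
locally bounded, $U\in C^1(\BB)$.

By \eqref{mass}, $U\le\Po u\le C$ for $|z|\le1/2$. So Lemma \ref{bootstrap} also
gives
$$
U(0)\le C,\qquad H_0(y)\le C\int_\BB V(w)\hH_w(y)\,d\mu(w).
$$
We apply this to $\varphi_au$, where $\varphi(0)=z$. Recall that
$V\hH=\Hs_b(U^p)$. Using \eqref{moebius} and \eqref{hess-cov}, we obtain
$$
U(z)\le C\rho(z)^{-a},\qquad
H_z(y)\le C\int_\BB\Phi(z,w)^{-a-1}V(w)\hH_w(y)\,d\mu(w)
$$
for $y\in\Bc$. Replace $z$ by $rz$ in the second inequality. By \eqref{Phi-est}
and $\mathsf k\ge\Phi^{-a-1}$, it follows that $H_{rz}(0)\le CH_z(0)$ for
$0\le r\le1$. By Lemma \ref{algebra}(i), we get
$|\nabla\sqrt U|\le C\sqrt{H_z(0)}$ on the segment from $0$ to $z$. Hence
$$
\sqrt{U(z)}\le\sqrt{U((1-\delta)z)}+C\delta\sqrt{H_z(0)} .
$$
Since $\rho((1-\delta)z)\ge\delta$, this proves \eqref{interpol}.
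\end{proof}

\section{Classification of constant $Q$-curvature}\label{classification}

Let $u$ be a solution with exceptional point $e$. We keep the notation of
Section \ref{extension}. Our aim is to show that $D$ vanishes identically.

Nothing is known about the size of $H$ near $e$, so we need a cut-off. A cut-off
in the variable $z$ does not commute with $K$. We use instead a convex function
of the polynomial $H$. Let $\ell=4+2a$, and define
$$
\Psi(H)=H(e)\left(1-\frac{H(-e)}{H(e)}\right)_+^{\ell},\qquad H\in\Co,
$$
with $\Psi(H)=0$ if $H(e)=0$. This is the perspective of the convex function
$(1-x)_+^\ell$. So $\Psi$ is continuous, convex and positively homogeneous of
degree one, and $0\le\Psi(H)\le4H(0)$. Let
$$
O=\{z\in\Bc:\ \ell\,\Phi(z,e)<\Phi(z,-e)\}.
$$
This is a neighbourhood of $e$ in $\Bc$.

\begin{lem}\label{dichotomy}
There are constants $C_0$ and $C$, independent of the solution, such that at
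each point $z\in\BB$ with $\Psi(\hH_z)>0$ one of the following holds:
\begin{itemize}
\item[(A)] $z\notin O$ and $\Psi(H_z)-\Psi(\hH_z)\ge-C_0D(z)$;
\item[(B)] $\Psi(\hH_z)\le C$.
\end{itemize}
\end{lem}

\begin{proof}
We first note that, for a non-negative Hermitian form $A$ and $|y|=1$,
\begin{equation}\label{form-est}
\big|\sqrt{A(y-z)}-\sqrt{\Phi(z,y)A(z)}\big|\le\sqrt{\tr A-d\cdot A(z)} .
\end{equation}
Indeed, let $M=I-|z|^2\pi_z$ and write $y-z=(|z|^2\pi_zy-z)+My$. The first
vector lies on the line through $z$ and has squared length $|z|^2\Phi(z,y)$. So
$A$ takes the value $\Phi(z,y)A(z)$ on it. For the second vector,
$A(My)\le\tr(AM)=\tr A-d\cdot A(z)$.

We drop the index $z$, and set
$$
t=\hH(0),\qquad s=E(0),\qquad \Phi_\pm=\Phi(z,\pm e).
$$
By \eqref{D}, the estimate \eqref{form-est} for $A_E$ gives
\begin{equation}\label{E-est}
|E(\pm e)-\Phi_\pm s|\le C\big(\sqrt{sD}+D\big).
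\end{equation}
Next, let $A$ be the quadratic part of $\hH$, and note that $\hH(z)=U\le4t$. By
\eqref{seminorm}, we have $|\sqrt t-\sqrt{A(z)}|\le\sqrt U$. Since
$\tau(\hH)\ge0$, it follows that
$$
\tfrac1d\tr A-A(z)\le t-A(z)\le2\sqrt{tU}.
$$
So \eqref{seminorm} and \eqref{form-est} give
\begin{equation}\label{H-est}
|\hH(\pm e)-\Phi_\pm t|\le Ct\,(U/t)^{1/4}.
\end{equation}

Let $\theta=1-\hH(-e)/\hH(e)\in(0,1]$. The differential of $\Psi$ at $\hH$ is
$\theta^{\ell-1}\Lambda$, where
$$
\Lambda(P)=\big(\ell-(\ell-1)\theta\big)P(e)-\ell P(-e).
$$
Put $\omega=(\ell-(\ell-1)\theta)\Phi_+-\ell\Phi_-$.

Suppose that $\omega\ge\theta/2$. Then $z\notin O$. By \eqref{E-est},
$$
\Lambda(E)\ge\tfrac12\theta s-C\big(\sqrt{sD}+D\big)\ge-CD/\theta .
$$
By convexity, $\Psi(H)-\Psi(\hH)\ge c\,\theta^{\ell-1}\Lambda(E)\ge-C_0D$. So
(A) holds.

Suppose that $\omega<\theta/2$. Since $\hH$ is convex and $\hH(e)>\hH(-e)$, we
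have $\hH(e)\ge t$. Hence $\Lambda(\hH)=\theta\hH(e)\ge\theta t$. Comparing this
with \eqref{H-est}, we get $\theta/2\le C(U/t)^{1/4}$. Together with
\eqref{interpol} and $H(0)\le t/(1-c)$, this gives
$$
t\le C\theta^{-4}U\le C\theta^{-4}\big(\delta^{-a}+\delta^2t\big).
$$
We take for $\delta$ a small multiple of $\theta^2$ and find
$t\le C\theta^{-4-2a}=C\theta^{-\ell}$. Then
$\Psi(\hH)=\theta^\ell\hH(e)\le4\theta^\ell t\le C$. So (B) holds.
\end{proof}

\begin{prop}\label{universal}
Let $\lambda=(C_0+1)/c$. Every solution with exceptional point $e$ satisfies
\begin{equation}\label{caccioppoli}
\int_\BB V\,\big(\Psi(\hH)-\lambda\tau(\hH)\big)_+\,D\,d\mu\le C .
\end{equation}
\end{prop}

\begin{proof}
We may assume that $D\not\equiv0$. Let $\Theta=\Psi-\lambda\tau$ and
$\chi=\Theta(\hH)_+$, so that $\chi\le\Psi(\hH)$. The function $\chi$ is
bounded: on $O$ by Lemma \ref{dichotomy}, and elsewhere by Proposition
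\ref{estimates}. Also, $|\Theta(H)|$ and $|\Theta(\hH)|$ are at most
$C\hH(0)$. By \eqref{hess-eq}, all integrals below are therefore finite.

Let $\phi=\tau(H)$. By \eqref{hess-eq} and Lemma \ref{algebra},
$$
\phi=K\big(V(\phi+cD)\big).
$$
Hence $\phi>0$ and $K(V\phi)\le\phi$. We use the symmetry of $\mathsf k$ and the
inequality
$$
2\chi(z)\chi(w)\le\chi(z)^2\frac{\phi(w)}{\phi(z)}
+\chi(w)^2\frac{\phi(z)}{\phi(w)}
$$
to conclude that
$$
\int V\chi\,K(V\chi)\,d\mu\le\int V\chi^2\,d\mu=\int V\chi\,\Theta(\hH)\,d\mu .
$$
On the other hand, $\Theta$ is convex and positively homogeneous. So
\eqref{hess-eq} and Jensen's inequality give
$\Theta(H)\le K(V\Theta(\hH))\le K(V\chi)$. It follows that
\begin{equation}\label{pairing}
\int V\chi\,\big(\Theta(H)-\Theta(\hH)\big)\,d\mu\le0 .
\end{equation}
Now
$$
\Theta(H)-\Theta(\hH)=\Psi(H)-\Psi(\hH)+(C_0+1)D .
$$
Consider a point where $\chi>0$. In case (A), the right-hand side is at least
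$D$. In case (B), it is at least $D-\Psi(\hH)$, and
$\chi\Psi(\hH)\le C\hH(0)$. So \eqref{pairing} yields
$$
\int V\chi D\,d\mu\le C\int V\hH(0)\,d\mu\le C . \qedhere
$$
\end{proof}

We can now prove the main result in the following form.

\begin{thm}\label{main-2}
Every solution with exceptional point $e$ has the form \eqref{bubble}.
\end{thm}

\begin{proof}
For $r>1$, let $\varphi$ be the hyperbolic translation along the diameter
through $\pm e$ with $j(\pm e)=r^{\mp1}$. Then $\varphi_au$ is again a solution
with exceptional point $e$. We apply \eqref{caccioppoli} to it. By
\eqref{hess-cov}, passing from $u$ to $\varphi_au$ composes all quantities with
$\varphi$, and multiplies
\begin{itemize}
\item $V$ by $j^\gamma$,
\item $\tau(H)$, $\tau(\hH)$ and $D$ by $j^{a+1}$, and
\item $\hH(\pm e)$ by $r^{\pm1}j^{a+1}$.
\end{itemize}
We have $\gamma+2(a+1)=h+2$ and $\varphi^*d\mu=j^{h+2}d\mu$. Changing variables
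and dividing by $r$, we obtain
$$
\int_\BB V\left(\hH(e)\Big(1-\frac{\hH(-e)}{r^2\hH(e)}\Big)_+^\ell
-\frac\lambda r\,\tau(\hH)\right)_+D\,d\mu\le\frac Cr .
$$
We let $r\to\infty$. By Fatou's lemma and continuity, $\hH_z(e)D(z)=0$ for all
$z\in\BB$.

Suppose that $\hH_z(e)=0$. Since $\hH=R+(1-c)E$, also $R_z(e)=0$. So
$R_z=\alpha\dist(\cdot,Z)^2$, where $\alpha>0$, $Z$ is a hyperplane through $e$,
and $\dist$ is the Euclidean distance. Then
\begin{equation}\label{tauR}
\tau(R_z)=\alpha\big(\dist(0,Z)^2-1\big)
\end{equation}
is not positive. But $0\le\tau(H_z)=\tau(R_z)-D(z)$. So $D(z)=0$ in this case as
well.

Thus $D\equiv0$. By Lemma \ref{algebra}, $H=\hH=R$, and \eqref{hess-eq} becomes
$$
R_z=\kappa_1\int_\BB\mathsf k(z,w)V(w)R_w\,d\mu(w).
$$
Suppose that $U$ is not constant. Then some $R_z$ vanishes on a hyperplane $Z$.
The kernel is positive, so every $R_w$ vanishes on $Z$. Hence
$R_w=\alpha(w)\dist(\cdot,Z)^2$ for all $w$. The value and the gradient of $R_w$
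at $w$ are $U(w)$ and $-\nabla U(w)/a$. It follows that $U$ is a constant
multiple of $\dist(\cdot,Z)^{-2a}$. By \eqref{tauR}, $\dist(0,Z)\ge1$. So in all
cases $U$ is a multiple of $\Phi_v^{-a}$ for some $v\in\Bc$.

Since $Gf\le U\le\Po u$, the function $u$ is the boundary value of $U$. If
$|v|=1$, then \eqref{int-S} gives
$\int\Phi_v^{-b}d\sigma=\hyp(b,b';\nu;1)=\infty$, because
$\nu-b-b'=-\gamma<0$. This contradicts $u^p\in L^1(\Sp)$. So $v\in\BB$, and
\eqref{eq} and \eqref{on-bubbles} determine the multiple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The kernel of $G$ is bounded below, and $G(u^p)$ is finite almost everywhere. So
$u^p\in L^1(\Sp)$. If $u$ is locally bounded on $\Sp\setminus\{e\}$, then
$G(u^p)$ is positive and continuous there, and Theorem \ref{main-2} applies.

Let $u\in L^{p+1}(\Sp)$. We show that $u$ is bounded by the usual lifting
argument (compare \cite{CLO}, \cite{Li}). By the Hardy--Littlewood--Sobolev
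inequality (see \cite{FS}, \cite{CLZ1}, \cite{CLZ2}), $G$ maps $L^r(\Sp)$ to
$L^t(\Sp)$ if $1<r<t<\infty$ and $1/r=1/t+\gamma/h$. Fix a finite $t>p+1$. Since
$u^{p-1}\in L^{h/\gamma}$, the operator
$$
T\psi=G\big(1_{\{u>M\}}u^{p-1}\psi\big)
$$
has norm at most $1/2$ on both $L^{p+1}$ and $L^t$, if $M$ is large. The
function $u-Tu$ is bounded. So the Neumann series shows that $u\in L^t$. For
large $t$, H\"older's inequality and \eqref{int-S} show that $G(u^p)$ is
bounded.
\end{proof}

Two comments are in order.

If $u$ is bounded, then so is $H$, and the cut-off is not needed. Pairing
$V\hH(0)$ with $V\tau(\hH)$ by means of $K$, and using \eqref{hess-eq} on either
side, gives
$$
\int_\BB V\big(\tau(H)E(0)+H(0)D\big)\,d\mu=0 .
$$
Both terms are non-negative and $H(0)>0$. So $D=0$ at once. This one identity
does, for all orders, the work of the identities of Obata \cite{Ob} and of
Jerison and Lee \cite{JL} on the sphere.

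The condition $a'>0$ is used for the positivity of $\G$ and for $c<1$. So the
proof says nothing about the remaining orders $h+2-d\le\gamma<h$ for
$\F=\HH,\OO$. It also uses the flat model in an essential way, and does not
apply to curved structures.

\section{$Q$-curvature equations on nilpotent groups}\label{nilpotent}

The group law of $\Nil$ is
$$
(x,t)(x',t')=\Big(x+x',\,t+t'+2\operatorname{Im}\sum x_i\bar x_i'\Big).
$$
Let $J(x,t)=((1+|x|^2)^2+|t|^2)^{-1}$. The Cayley transform
$\mathsf c:\Nil\to\Sp\setminus\{e\}$ satisfies
\begin{equation}\label{cayley}
\Phi(\mathsf c\xi,\mathsf c\eta)=4J(\xi)J(\eta)\|\xi^{-1}\eta\|^4,
\end{equation}
and its Jacobian is a constant multiple of $J^h$. Left translations and
dilations of $\Nil$ correspond to a group of isometries which is transitive on
$\BB$. For these facts, see \cite{CDKR}, \cite{FL}, \cite{CLZ1}, \cite{CLZ2}.

\begin{proof}[Proof of Corollary \ref{group}]
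We have $2h-2\gamma=4a$ and $a+b=h$. By \eqref{cayley}, the substitution
$w=\mathrm{const}\cdot J^a\,u\circ\mathsf c$ turns \eqref{HLS} into \eqref{eq}.
It preserves local boundedness and membership in $L^{p+1}$. So the first claim
follows from Theorem \ref{main} and transitivity.

In the two differential equations, the operator $P$ is left invariant, formally
self-adjoint and homogeneous of degree $2\gamma$. Its fundamental solution
$\Gamma$ is a positive multiple of $\|\cdot\|^{2\gamma-2h}$; see \cite{Ka} for
the sub-Laplacian and \cite{BFM} for its CR invariant powers. It remains to show
that a smooth positive solution of $Pw=w^p$ is a multiple of a solution of
\eqref{HLS}. We follow the test function method, as in \cite{CDM}.

Let $B_r$ be the gauge ball of radius $r$. Let $\beta_r$ be the dilates of a
smooth cut-off function, equal to $1$ on $B_r$ and supported in $B_{2r}$. With
$l=2\gamma p/(p-1)$, we have $|P\beta_r^l|\le Cr^{-2\gamma}\beta_r^{l/p}$. Hence
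$$
\int\beta_r^lw^p=\int wP\beta_r^l
\le Cr^{-2\gamma}r^{2h(1-1/p)}\Big(\int\beta_r^lw^p\Big)^{1/p}.
$$
So the mean of $w^p$ over $B_r$ tends to $0$ as $r\to\infty$, and so does the
mean of $w$. Next, $P(\beta_r\Gamma)$ is the sum of the Dirac measure at the
origin and a function of size $O(r^{-2h})$ which is supported in $B_{2r}$.
Therefore
$$
w(0)=\int\beta_r\Gamma w^p+O\Big(r^{-2h}\int_{B_{2r}}w\Big).
$$
Letting $r\to\infty$ gives $w(0)=\int\Gamma w^p$. By left invariance, the
corresponding formula holds at every point.
\end{proof}

\begin{rem}\label{planes}
The integral form of the method of moving planes \cite{CLO} rests on one
inequality. Two points on the same side of a mirror must be closer to each other
than one of them is to the image of the other. On the Heisenberg group, this
fails for the automorphism $(x,t)\mapsto(\bar x,-t)$, which exchanges the
half-spaces $t>0$ and $t<0$. For $m=2$, the points $(i,\varepsilon)$ and
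$(-i,\varepsilon)$ have gauge distance $2$. The image $(i,-\varepsilon)$ of the
second point has distance $\sqrt{2\varepsilon}$ from the first.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Al1} S.~Alesker, \emph{Non-commutative linear algebra and
plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math.
\textbf{127} (2003).

\bibitem{Al2} S.~Alesker, \emph{Plurisubharmonic functions on the octonionic
plane and $Spin(9)$-invariant valuations on convex sets}, J. Geom. Anal.
\textbf{18} (2008).

\bibitem{AC} L.~Ambrosio and X.~Cabr\'e, \emph{Entire solutions of semilinear
elliptic equations in $\R^3$ and a conjecture of De Giorgi}, J. Amer. Math. Soc.
\textbf{13} (2000).

\bibitem{BCN} H.~Berestycki, L.~Caffarelli and L.~Nirenberg, \emph{Further
qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola
Norm. Sup. Pisa \textbf{25} (1997).

\bibitem{Br} T.~Branson, \emph{Sharp inequalities, the functional determinant,
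and the complementary series}, Trans. Amer. Math. Soc. \textbf{347} (1995).

\bibitem{BFM} T.~Branson, L.~Fontana and C.~Morpurgo, \emph{Moser--Trudinger and
Beckner--Onofri's inequalities on the CR sphere}, Ann. of Math. \textbf{177}
(2013).

\bibitem{CGS} L.~Caffarelli, B.~Gidas and J.~Spruck, \emph{Asymptotic symmetry
and local behavior of semilinear elliptic equations with critical Sobolev
growth}, Comm. Pure Appl. Math. \textbf{42} (1989).

\bibitem{CDM} G.~Caristi, L.~D'Ambrosio and E.~Mitidieri, \emph{Representation
formulae for solutions to some classes of higher order systems and related
Liouville theorems}, Milan J. Math. \textbf{76} (2008).

\bibitem{CLMR} G.~Catino, Y.~Y.~Li, D.~Monticelli and A.~Roncoroni, \emph{A
Liouville theorem in the Heisenberg group}, arXiv:2310.10469.

\bibitem{CLO} W.~Chen, C.~Li and B.~Ou, \emph{Classification of solutions for an
integral equation}, Comm. Pure Appl. Math. \textbf{59} (2006).

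\bibitem{CLZ1} M.~Christ, H.~Liu and A.~Zhang, \emph{Sharp
Hardy--Littlewood--Sobolev inequalities on quaternionic Heisenberg groups},
Nonlinear Anal. \textbf{130} (2016).

\bibitem{CLZ2} M.~Christ, H.~Liu and A.~Zhang, \emph{Sharp
Hardy--Littlewood--Sobolev inequalities on the octonionic Heisenberg group},
Calc. Var. Partial Differential Equations \textbf{55} (2016).

\bibitem{CDKR} M.~Cowling, A.~Dooley, A.~Kor\'anyi and F.~Ricci, \emph{An
approach to symmetric spaces of rank one via groups of Heisenberg type}, J.
Geom. Anal. \textbf{8} (1998).

\bibitem{FV} J.~Flynn and J.~V\'etois, \emph{Liouville-type results for the CR
Yamabe equation in the Heisenberg group}, arXiv:2310.14048.

\bibitem{FS} G.~B.~Folland and E.~M.~Stein, \emph{Estimates for the
$\bar\partial_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl.
Math. \textbf{27} (1974).

\bibitem{FL} R.~L.~Frank and E.~H.~Lieb, \emph{Sharp constants in several
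inequalities on the Heisenberg group}, Ann. of Math. \textbf{176} (2012).

\bibitem{GV} N.~Garofalo and D.~Vassilev, \emph{Symmetry properties of positive
entire solutions of Yamabe-type equations on groups of Heisenberg type}, Duke
Math. J. \textbf{106} (2001).

\bibitem{GG} A.~R.~Gover and C.~R.~Graham, \emph{CR invariant powers of the
sub-Laplacian}, J. Reine Angew. Math. \textbf{583} (2005).

\bibitem{GJMS} C.~R.~Graham, R.~Jenne, L.~Mason and G.~Sparling,
\emph{Conformally invariant powers of the Laplacian. I. Existence}, J. London
Math. Soc. \textbf{46} (1992).

\bibitem{GJ} C.~R.~Graham and A.~Juhl, \emph{Holographic formula for
$Q$-curvature}, Adv. Math. \textbf{216} (2007).

\bibitem{GZ} C.~R.~Graham and M.~Zworski, \emph{Scattering matrix in conformal
geometry}, Invent. Math. \textbf{152} (2003).

\bibitem{IMV} S.~Ivanov, I.~Minchev and D.~Vassilev, \emph{Solution of the qc
Yamabe equation on a 3-Sasakian manifold and the quaternionic Heisenberg group},
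Anal. PDE \textbf{16} (2023).

\bibitem{JL} D.~Jerison and J.~M.~Lee, \emph{Extremals for the Sobolev
inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math.
Soc. \textbf{1} (1988).

\bibitem{J} A.~Juhl, \emph{Holographic formula for $Q$-curvature. II}, Adv.
Math. \textbf{226} (2011).

\bibitem{Ka} A.~Kaplan, \emph{Fundamental solutions for a class of hypoelliptic
PDE generated by composition of quadratic forms}, Trans. Amer. Math. Soc.
\textbf{258} (1980).

\bibitem{Li} Y.~Y.~Li, \emph{Remark on some conformally invariant integral
equations: the method of moving spheres}, J. Eur. Math. Soc. \textbf{6} (2004).

\bibitem{Lin} C.-S.~Lin, \emph{A classification of solutions of a conformally
invariant fourth order equation in $\R^n$}, Comment. Math. Helv. \textbf{73}
(1998).

\bibitem{LW} D.~Lin and W.~Wu, \emph{Rigidity of conformal metrics with constant
sixth-order $Q$-curvature}, arXiv:2610.06573.

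\bibitem{Mo} G.~D.~Mostow, \emph{Strong rigidity of locally symmetric spaces},
Ann. of Math. Studies \textbf{78}, Princeton University Press, 1973.

\bibitem{Ob} M.~Obata, \emph{The conjectures on conformal transformations of
Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971/72).

\bibitem{PV} J.~V.~Prajapat and A.~S.~Varghese, \emph{Symmetry and
classification of solutions to an integral equation in the Heisenberg group},
Math. Ann. (2025).

\bibitem{Ve} J.~V\'etois, \emph{Uniqueness of conformal metrics with constant
$Q$-curvature on closed Einstein manifolds}, Potential Anal. \textbf{61} (2024).

\bibitem{WX} J.~Wei and X.~Xu, \emph{Classification of solutions of higher order
conformally invariant equations}, Math. Ann. \textbf{313} (1999).

\end{thebibliography}

\end{document}
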